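\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Slicing with vector potentials]{Slicing with vector potentials and scalar curvature rigidity of convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop a dimension descent in which capillary boundary conditions are replaced by a weight and a vector-valued potential. Consider a compact $n$-manifold with corners and scalar curvature $R\ge -n(n-1)\kappa^2$, whose mean curvatures and dihedral angles satisfy a trace norm comparison with sphere-valued maps of nonzero degree. We prove, in every dimension and with no spin assumption, that it is a convex domain in Euclidean space or in the upper half-space model of hyperbolic space. This extends both four-dimensional theorems of Ko and Yao. It proves Gromov's comparison for parabolically convex hyperbolic domains, and dihedral rigidity for simple Euclidean and parabolic polytopes, for manifolds of arbitrary topology. We also remove the spin assumption from the rigidity theorems of B\"ar--Brendle--Chow--Hanke and Chow for initial data sets with smooth boundary.
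\end{abstract}

\maketitle

\section{Introduction}

A lower bound on scalar curvature limits how mean convex the boundary of a manifold can be. Gromov \cite{Gro} proposed several sharp forms of this principle. Their models are convex Euclidean domains, convex polytopes, and hyperbolic domains that are \emph{parabolically convex}, that is, convex in the coordinates of the upper half-space.

For spin manifolds, much of this picture has been confirmed with the Dirac operator. Smooth Euclidean domains were treated by Gromov \cite{Gro} and Lott \cite{Lott}. B\"ar--Brendle--Chow--Hanke \cite{BBCH} found a formulation that needs no model: if $R\ge0$ and $H\ge\|dN\|_{\tr}$ for a map $N:\partial M\to S^{n-1}$ of positive degree, then $M$ is a convex domain. Their theorem covers initial data sets, and Chow \cite{Chow} recently weakened its boundary condition. Dihedral rigidity of polytopes was studied by Wang--Xie--Yu \cite{WXY}, Brendle \cite{Bre} and Bi \cite{Bi1}. For hyperbolic models, see Wang--Xie \cite{WX}, Chai--Wan \cite{CW}, and the theorem of Sun discussed in \cite{JW}.

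The variational approach needs no spin structure and has relied on capillary hypersurfaces. Li \cite{Li} used them for three-dimensional polyhedra, and Wang--Wang--Zhu \cite{WWZ} for balls of dimension at most four. Ko and Yao \cite{KY} introduced capillary minimal slicing and obtained scale-invariant rigidity theorems for smooth convex domains in $\R^4$ and $\mathbb H^4$. One obstacle to going higher is that capillary minimizers are known to be smooth only up to ambient dimension four \cite{CEL}.

Singular slices can now be handled by the conformal blow-up method of Bi--Hao--He--Shi--Zhu \cite{BHHSZ} and Brendle--Wang \cite{BW}; see also \cite{BZ}. Wang--Wang--Xie--Zhu adapted it to capillary hypersurfaces and extended the Euclidean theorem of \cite{KY} as follows.

\begin{thm}[\cite{WWXZ}]\label{thm:known}
Let $M^n$, $n\ge3$, be compact and connected with $R\ge0$. Let $\bar M\subset\R^n$ be a smooth, bounded, strictly convex domain with mean curvature $\bar H$. If a smooth map $f:\partial M\to\partial\bar M$ has nonzero degree and $H\ge\|df\|\,\bar H\circ f$, then $M$ is isometric to $\bar M$ up to scale.
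\end{thm}

In hyperbolic space, the spin assumption has been removed for geodesic balls, by Lu \cite{Lu} for $n\le5$ and by Jiang--Wang \cite{JW} for all $n\ge3$. To our knowledge, nonspin rigidity in general dimension has remained open for other parabolically convex domains, for weakly convex Euclidean domains, for general simple polytopes, and for initial data sets. This paper settles these cases.

\subsection{Main results}
Degrees are taken in $\mathbb Z$ on oriented manifolds, or in $\mathbb Z/2$ on arbitrary ones. All statements hold with either convention. The trace norm $\|\cdot\|_{\tr}$ is the sum of the singular values, and superscripts denote components in $\R^k$.

We begin with the slicing theorem. Let $(X^k,g)$ be compact with smooth boundary, possibly disconnected. A \emph{potential} on $X$ is a map $\Phi=\Psi/\tau$ from the interior $\mathring X$ to $\R^k$, where $\Psi$ and $\tau$ are smooth on $X$, $\tau>0$ on $\mathring X$, and
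\[
\tau=0,\qquad 0<2|d\tau|<|\Psi|\qquad\text{on }\partial X .
\]
Its degree is the algebraic number of preimages of a small regular value of $\Psi$. For $k\ge2$ this is the degree of $\Psi/|\Psi|$ on $\partial X$. For a weight $w\in C^\infty(X)$ and an orthonormal frame $\nu_1,\dots,\nu_k$ at a point of $\mathring X$, put
\begin{align*}
R_w&=R-2\Delta w-|\nabla w|^2,\\
Q&=R_w+|\Phi|^2-2\sum_{l=1}^k\partial_{\nu_l}\Phi^l+\frac{(\Phi^k+\partial_{\nu_k}w)^2}{k-1}.
\end{align*}
The last term is omitted when $k=1$.

\begin{thm}\label{thm:slicing}
If $\Phi$ is a potential of nonzero degree and $w$ is any weight, then $Q\le0$ for some orthonormal frame at some point of $\mathring X$.
\end{thm}

We turn to rigidity. Let $\mathbb M_0=(\R^n,g_E)$, and for $\kappa>0$ let $\mathbb M_\kappa=(\{x_n>0\},(\kappa x_n)^{-2}g_E)$. Convexity in $\mathbb M_\kappa$ always refers to the Euclidean coordinates. A \emph{manifold with corners} is a set $M=\bigcap_i\{\rho_i\ge0\}$ cut out of a smooth manifold by finitely many smooth functions, such that at each point of $M$ the vanishing $\rho_i$ have independent differentials. The face $F_i=M\cap\{\rho_i=0\}$ has outward unit normal $\eta_i$ and mean curvature $H_i$. Maps $N_i:F_i\to S^{n-1}$ satisfying \eqref{eq:angle} below have a degree $\deg N$, defined in Section~\ref{sec:setup} by interpolating across the corners. For a smooth boundary it is the usual degree.

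\begin{thm}\label{thm:main}
Let $(M^n,g)$, $n\ge2$, be a compact connected Riemannian manifold with corners, let $\kappa\ge0$, and let $N_i:F_i\to S^{n-1}$ be smooth. Suppose that
\begin{align}
R&\ge-n(n-1)\kappa^2&&\text{on }M,\label{eq:scal}\\
H_i+(n-1)\kappa N_i^n&\ge\|dN_i\|_{\tr}&&\text{on }F_i,\label{eq:mean}\\
\langle N_i,N_j\rangle&\ge\langle\eta_i,\eta_j\rangle&&\text{on }F_i\cap F_j,\ i\ne j,\label{eq:angle}
\end{align}
and that $\deg N\neq0$. Then there is an isometry of $M$ onto a convex domain in $\mathbb M_\kappa$, under which each $N_i$ becomes the outward Euclidean unit normal of $F_i$.
\end{thm}

Conversely, every compact convex domain with corners in $\mathbb M_\kappa$ satisfies \eqref{eq:scal}--\eqref{eq:angle} with equality. Our first corollary extends both rigidity theorems of \cite{KY}.

\begin{cor}\label{cor:KY}
Let $M^n$ be compact and connected, with smooth boundary and $R\ge-n(n-1)\kappa^2$. Let $\bar M\subset\R^n$ be a smooth compact convex domain with Gauss map $\bar N$ and Euclidean mean curvature $\bar H$. Let $f:\partial M\to\partial\bar M$ be smooth of nonzero degree, and suppose that
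\[
\hat H:=H+(n-1)\kappa\,\bar N^n\circ f\ge0,\qquad \hat H^2g|_{\partial M}\ge f^*(\bar H^2g_E).
\]
Then $M$ is isometric to a convex domain in $\mathbb M_\kappa$ with Gauss map $\bar N\circ f$. If $n\ge3$ and $\partial\bar M$ has positive principal curvatures, then $f$ becomes the restriction of a map $x\mapsto\lambda x+b$ with $\lambda>0$.
\end{cor}

\begin{rem}
(1) The Euclidean hypotheses of \cite{KY} are the case where $n=4$, $\kappa=0$ and $f$ is a diffeomorphism. Their hyperbolic hypotheses imply ours with $\kappa$ equal to their scaling factor $c$. Indeed, $Rg\ge-n(n-1)g_{\mathbb H}$ gives $R\ge-n(n-1)c^2$, and $(H_{\mathbb H}+(n-1)\bar N^n)^2g_{\mathbb H}=\bar H^2g_E$. We need no comparison map in the interior.

(2) The last assertion fails for weakly convex $\bar M$. If $\partial\bar M$ contains a cylindrical band, lengthening the band preserves the hypotheses with $\kappa=0$.
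\end{rem}

The second corollary gives Gromov's hyperbolic comparison \cite[Section 3.5]{Gro} and dihedral rigidity together.

\begin{cor}\label{cor:Gromov}
Let $M^n$ be a compact connected manifold with corners and $R\ge-n(n-1)\kappa^2$. Let $\bar M\subset\mathbb M_\kappa$ be a compact convex domain with corners. Let $f:\partial M\to\partial\bar M$ have nonzero degree and restrict to smooth maps $F_i\to\bar F_i$, with $\|df\|\le1$ on $F_i$ unless $\bar F_i$ lies in a Euclidean hyperplane. Suppose that, compared with $\bar M$ through $f$, the mean curvatures of $M$ are no smaller and its interior dihedral angles are no larger.

Then all these curvature and angle inequalities are equalities, and $M$ is isometric to a convex domain in $\mathbb M_\kappa$. If $\bar M$ is a simple polytope, this domain is a polytope with faces parallel to those of $\bar M$. If $n\ge3$ and $\partial\bar M$ is smooth with positive Euclidean principal curvatures, then $f$ extends to an isometry.
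\end{cor}

Finally, let $q$ be a symmetric $2$-tensor. The initial data set $(M,g,q)$ satisfies the \emph{dominant energy condition} if $R+(\tr q)^2-|q|^2\ge2|\dv q-d\tr q|$.

\begin{thm}\label{thm:ids}
Let $(M^n,g,q)$, $n\ge2$, be a compact connected initial data set with smooth boundary that satisfies the dominant energy condition. Suppose that a smooth map $N:\partial M\to S^{n-1}$ of nonzero degree satisfies
\[
H\ge\sqrt{(\tr_{\partial M}q)^2+\|dN\|_{\tr}^2}.
\]
Then there is $u\in C^\infty(M)$ with $u|_{\partial M}=0$ and $\nabla^2u=\sqrt{1+|\nabla u|^2}\,q$, such that $(M,g+du^2)$ is isometric to a convex Euclidean domain with Gauss map $N$. In other words, $(M,g,q)$ is a spacelike graph over this domain in Minkowski space.
\end{thm}

For spin manifolds this is \cite[Theorem 1.3]{Chow}, which generalizes the smooth-boundary theorem of \cite{BBCH}.

\subsection{Outline of the proof}
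The main point is that the boundary conditions can be moved into the interior. Near the faces we choose $\Phi$ and $w$ with leading terms $\Phi=\Lambda\sum\beta_iN_i$ and $\nabla w=-\Lambda\sum\beta_i\eta_i$, where $\beta_i$ is a cutoff function of the distance to $F_i$. In $Q$, the terms of order $1$, $\Lambda$ and $\Lambda^2$ are controlled by \eqref{eq:scal}, \eqref{eq:mean} and \eqref{eq:angle} respectively. Theorem~\ref{thm:slicing} then shows that these inequalities cannot all be strict. For $\kappa=0$ and smooth boundary, this strict comparison was first proved in \cite[Theorem 2.1]{WWXZ}. Our proof does not use it.

We prove Theorem~\ref{thm:slicing} by Schoen--Yau descent with Gromov's $\mu$-bubbles, using one component of $\Phi$ at each step. Only interior regularity is needed. The quantity $R_w$ is Perelman's weighted scalar curvature, and potentials have a similar role for Callias operators \cite{CZ,WXYc}. To remove the singular set of a slice, we make the next potential blow up before reaching it. This combines the shielding idea of Lesourd--Unger--Yau \cite{LUY} with a superharmonic function of the kind used in \cite{BHHSZ,BW}. The curvature gained is a Hardy term; Hardy inequalities near singular sets are also used by Bi \cite{Bi2}.

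In the equality case, the Hahn--Banach theorem produces a static potential, in the spirit of \cite{Cor,HL}. Neumann problems and the Reilly formula of Li--Xia \cite{LX} then give the coordinates of the model. Metric variations and the classical Reilly formula are also the tools for rigidity in \cite{WWXZ}.

For Theorem~\ref{thm:ids} we use the regularized Jang equation of Schoen--Yau \cite{SY} with Yau's boundary computation \cite{Yau}; compare \cite{BW2,JW}. We allow a drift and a nonsymmetric $q$, which makes the Hahn--Banach multiplier parallel. It then takes the place of the spinor current in \cite{Chow}.

\subsection{Discussion}
We use the independence of the normals at a corner, so our polytopes are simple. For metrics on a Euclidean polytope itself, the spinorial result \cite{Bi1} has no such restriction. We do not treat initial data sets with corners.

\subsection{Organization}
Section~2 contains the set-up and the variational formulas. Section~3 converts the boundary conditions into a potential. Section~4 proves Theorem~\ref{thm:slicing}, and Section~5 proves the rigidity statements. The appendix treats the Jang equation.

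\section{Preliminaries}

\subsection{Set-up}\label{sec:setup}
Second fundamental forms are derivatives of the unit normal, so Euclidean balls have $H>0$. The standard basis of $\R^n$ is $e_1,\dots,e_n$. If $L$ maps a $k$-dimensional Euclidean space linearly to $\R^k$, then $\|L\|_{\tr}$ is the maximum of $\sum_lL^l(\nu_l)$ over orthonormal frames.

Let $M$ be a compact manifold with corners, and extend $g$ slightly beyond $M$. Let $s_i\in C^\infty(M)$ be positive off $F_i$ and equal to the distance from $\{\rho_i=0\}$ near $F_i$. Near $F_i$ we put $\eta_i=-\nabla s_i$ and $H_i=-\Delta s_i$. We extend $N_i$ to a sphere-valued map there, with $dN_i(\eta_i)=0$ along $F_i$. On $F_{ij}=F_i\cap F_j$, let $\alpha_{ij}\in(0,\pi)$ be the angle between $\eta_i$ and $\eta_j$. The outward conormal of $F_i$ along $F_{ij}$ is
\[
\eta_{ij}=(\eta_j-\cos\alpha_{ij}\,\eta_i)/\sin\alpha_{ij}.
\]

Assume \eqref{eq:angle}. If $c_i\ge0$ are not all zero and $i$ runs over the faces through a boundary point, then $|\sum c_iN_i|\ge|\sum c_i\eta_i|>0$ at that point. By compactness there is $\epsilon_0>0$ such that
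\begin{equation}\label{eq:nonzero}
\Big|\sum c_iN_i(x)\Big|\ge\epsilon_0\sum c_i
\end{equation}
for $x\in M$, whenever $c_i\ge0$ and $c_i=0$ for all $i$ with $s_i(x)\ge\epsilon_0$. Choose continuous functions $c_i\ge0$ that are positive on $F_i$ and vanish on $\{s_i\ge\epsilon_0\}$. We define $\deg N$ as the degree of $\sum c_iN_i/|\sum c_iN_i|$ on $\partial M$. The choices form a convex set, so $\deg N$ depends neither on them nor on the metric.

\begin{lem}\label{lem:onto}
If $\deg N\ne0$, then every $y\in S^{n-1}$ is a linear combination of the vectors $N_i(x)$ with $x\in F_i$, for some $x\in\partial M$.
\end{lem}
\begin{proof}
The map defining $\deg N$ is onto. Let the supports of the $c_i$ shrink to $F_i$ and pass to a limit of preimages of $y$. The normalized coefficients stay bounded by \eqref{eq:nonzero}.
\end{proof}

At a point of $F_i$, take a singular value decomposition $dN_i=\sum\lambda_l\,\theta^l\otimes E_l$. Let $S_i=\sum\lambda_l\,\theta^l\otimes\theta^l$. This is the continuous tensor $(dN_i^*dN_i)^{1/2}$ on $F_i$. For any metric $g'$,
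\begin{equation}\label{eq:trace}
\|dN_i\|_{\tr,g'}\le\sum\lambda_l|\theta^l|_{g'}\le\tfrac12(\tr_gS_i+\tr_{g'}S_i),
\end{equation}
with equality for $g'=g$.

\subsection{Variational formulas}

\begin{lem}\label{lem:stable}
Let $\Sigma$ be a smooth hypersurface in $\mathring X^k$, not necessarily complete, with unit normal $\nu$. Suppose that it is a stable critical point, for compactly supported variations, of $\int_{\partial\Omega}e^w+\int_\Omega\phi e^w$, where $\nu$ points out of $\Omega$. Put
\[
B=R_w+\phi^2-2\partial_\nu\phi+\frac{(\phi+\partial_\nu w)^2}{k-1}.
\]
Then for each positive $G\in C^\infty(\Sigma)$ there is $w'\in C^\infty(\Sigma)$ with
\[
R^\Sigma_{w'}\ge B-\frac{\Delta_wG}{G}+\frac12|\nabla\log G|^2,
\]
where $\Delta_w=\Delta_\Sigma+\langle\nabla w,\nabla\,\cdot\,\rangle$.
\end{lem}
\begin{proof}
Unmarked derivatives are taken on $\Sigma$. The first variation gives $H+\partial_\nu w+\phi=0$. The second variation says that the operator
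\[
\mathcal L=-\Delta_w-\Ric(\nu,\nu)-|A|^2+\nabla_X^2w(\nu,\nu)+\partial_\nu\phi
\]
is nonnegative. Hence $\mathcal Le^z\ge0$ for some $z\in C^\infty(\Sigma)$. On compact components, take the first eigenfunction. On the others, use the exhaustion argument of \cite[Theorem 1]{FCS}, which does not require completeness. Now substitute
\[
2\Ric(\nu,\nu)=R-R^\Sigma+H^2-|A|^2,\qquad \nabla_X^2w(\nu,\nu)=\Delta_Xw-\Delta w-H\partial_\nu w .
\]
Since $|A|^2\ge H^2/(k-1)$, we obtain
\[
R^\Sigma_{w+z}-|\nabla z|^2\ge R_w+(H+\partial_\nu w)^2+|A|^2-2\partial_\nu\phi\ge B .
\]
Put $y=\frac12\log G$ and $w'=w+z+y$. Then
\[
R^\Sigma_{w'}\ge B+|\nabla z|^2-2\langle\nabla z,\nabla y\rangle-2\Delta_wy-|\nabla y|^2\ge B-2\Delta_wy-2|\nabla y|^2,
\]
which is the assertion.
\end{proof}

Next, let a dot denote the derivative along $g+th$ at $t=0$, on a manifold with corners. The standard formulas are
\begin{align*}
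\dot R&=\dv(\dv h-d\tr h)-\langle\Ric,h\rangle,\\
2\dot H_i&=(d\tr h-\dv h)(\eta_i)-\dv_{F_i}\big(h(\eta_i,\cdot)^T\big)-\langle A_i,h\rangle,\\
2\dot\alpha_{ij}&=h(\eta_i,\eta_{ij})+h(\eta_j,\eta_{ji}).
\end{align*}
For $V\in C^\infty(M)$, integration by parts on $M$ and on the faces gives
\begin{multline}\label{eq:green}
\int_MV\dot R+2\sum_i\int_{F_i}V\dot H_i+2\sum_{i<j}\int_{F_{ij}}V\dot\alpha_{ij}\\
=\int_M\langle\nabla^2V-(\Delta V)g-V\Ric,h\rangle-\sum_i\int_{F_i}\big\langle VA_i-(\partial_{\eta_i}V)g|_{F_i},h\big\rangle .
\end{multline}

\subsection{A Reilly formula}
Suppose that $V>0$ satisfies the static equation
\begin{equation}\label{eq:static}
\nabla^2V-(\Delta V)g-V\Ric=0 .
\end{equation}
Following Li--Xia \cite{LX}, consider the torsion-free connection $D_v\xi=\nabla_v\xi+\langle v,\xi\rangle\nabla\log V$. Put $\hat A_i=A_i-(\partial_{\eta_i}\log V)g|_{F_i}$.

\begin{lem}\label{lem:reilly}
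Let $\xi$ be a smooth vector field, and write $\xi=\xi^T+p_i\eta_i$ on $F_i$. Then
\begin{multline*}
\int_MV\big(\tr(D\xi\circ D\xi)-(\tr D\xi)^2\big)\\
=\sum_i\int_{F_i}V\big(2\xi^T(p_i)-\hat A_i(\xi^T,\xi^T)-H_ip_i^2\big)-\sum_{i\ne j}\int_{F_{ij}}Vp_i\langle\xi,\eta_{ij}\rangle .
\end{multline*}
\end{lem}
\begin{proof}
We have $V\tr D\xi=\dv(V\xi)$. The Ricci tensor of $D$ is $\Ric-V^{-1}\nabla^2V+V^{-1}(\Delta V)g=0$. By the Ricci identity, the integrand on the left is therefore the divergence of $V(D_\xi\xi-(\tr D\xi)\xi)$. On $F_i$ the terms with $D_{\eta_i}\xi$ cancel, and the normal component of this field is
\[
V\big(\xi^T(p_i)-\hat A_i(\xi^T,\xi^T)-H_ip_i^2\big)-p_i\dv_{F_i}(V\xi^T).
\]
Integrating the last term by parts proves the formula.
\end{proof}

\section{Local estimates}

In this section we turn strict boundary inequalities into a potential with $Q>0$ near the boundary.

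\begin{prop}\label{prop:collar}
Let $\kappa\ge0$ and $w_0\in C^\infty(M)$, where $\kappa=0$ or $w_0=0$. Suppose that at the points of $\partial M$, $F_i$ and $F_{ij}$ respectively,
\begin{gather*}
R_{w_0}>-n(n-1)\kappa^2,\qquad H_i+\partial_{\eta_i}w_0+(n-1)\kappa N_i^n>\|dN_i\|_{\tr},\\
\langle N_i,N_j\rangle>\langle\eta_i,\eta_j\rangle .
\end{gather*}
Let $\mathcal U=\bigcup_i\{s_i<\epsilon\}$ with $\epsilon$ sufficiently small. Then there are a smooth compact domain $X\subset\mathring M$ with $M\setminus\mathcal U\subset\mathring X$, a weight $w$ and a potential $\Phi$ on $X$ such that:
\begin{enumerate}
\item $\deg\Phi=\deg N$;
\item $w=w_0$ and $\Phi=(n-1)\kappa e_n$, to infinite order, on $M\setminus\mathcal U$;
\item $Q>0$ for all frames over $\mathring X\cap\mathcal U$.
\end{enumerate}
\end{prop}
\begin{proof}
By compactness there is $\delta>0$ such that the following holds for small $\epsilon<\epsilon_0$. The first inequality is true on $\mathcal U$, the second is true with margin $\delta$ on $\{s_i<\epsilon\}$, and the third is true on $\{s_i<\epsilon\}\cap\{s_j<\epsilon\}$.

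Let $\chi\ge0$ be smooth, nonincreasing, and positive exactly on $(-\infty,\epsilon)$. Put $\beta(s)=e^{-\kappa^2s/\delta}\chi(s)$, so that $-\beta'\ge\kappa^2\beta/\delta$. Write
\[
\beta_i=\beta(s_i),\qquad\beta_i'=\beta'(s_i),\qquad b=\sum\beta_i,\qquad\Phi_0=\sum\beta_iN_i .
\]
By \eqref{eq:nonzero}, $\Phi_0\neq0$ on $\mathcal U=\{b>0\}$. Choose a regular value $b_0\in(0,\beta(0))$ of $b$, and set $X=\{b\le b_0\}$ and $\tau=b_0-b$. Choose $K$ with $K|\Phi_0|>2|d\tau|$ on $\partial X$. Let $\gamma\ge0$ be smooth on $\mathring X$, equal to $K/\tau$ near $\partial X$, and zero on $\{b\le b_0/2\}$. For $\Lambda>0$ define
\[
w=w_0-\Lambda\sum_i\int_{s_i}^\infty\beta(s)\,ds,\qquad\Phi=(n-1)\kappa e_n+(\Lambda+\gamma)\Phi_0 .
\]
Then $\tau\Phi$ is smooth on $X$ and equals $K\Phi_0$ on $\partial X$, so $\Phi$ is a potential. Property (1) holds because $\Phi_0$ has no zero between $\partial X$ and $\partial M$. Property (2) is clear.

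Fix a frame, and define unit vectors $y_i\in\R^n$ by $y_i^l=\langle\eta_i,\nu_l\rangle$. Below, $C$ is independent of $\Lambda$. Since $\nabla w=\nabla w_0-\Lambda\sum\beta_i\eta_i$, we have
\begin{align*}
R_w&=R_{w_0}+2\Lambda\sum\big(|\beta_i'|+\beta_i(H_i+\partial_{\eta_i}w_0)\big)-\Lambda^2\Big|\sum\beta_i\eta_i\Big|^2,\\
|\Phi|^2&\ge(n-1)^2\kappa^2+2(n-1)\kappa\Lambda\sum\beta_iN_i^n+(\Lambda^2+\gamma^2)|\Phi_0|^2-C\gamma,\\
\sum_l\partial_{\nu_l}\Phi^l&\le\Lambda\sum\big(|\beta_i'|\langle y_i,N_i\rangle+\beta_i\|dN_i\|_{\tr}\big)+|\nabla\gamma||\Phi_0|+C\gamma .
\end{align*}
The inequality $x^2/(n-1)\ge2\kappa x-(n-1)\kappa^2$ and the condition $\kappa w_0=0$ give
\[
\frac{(\Phi^n+\partial_{\nu_n}w)^2}{n-1}\ge(n-1)\kappa^2-2\kappa\Lambda\sum\beta_i|N_i-y_i|-C\gamma .
\]
The angle inequality gives $|\Phi_0|\ge|\sum\beta_i\eta_i|$. Adding up, we find
\[
Q\ge R_{w_0}+n(n-1)\kappa^2+\Lambda\sum\big(2\delta\beta_i+|\beta_i'||N_i-y_i|^2-2\kappa\beta_i|N_i-y_i|\big)+E,
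\]
where $E=\gamma^2|\Phi_0|^2-2|\nabla\gamma||\Phi_0|-C\gamma$. Since $|\beta_i'|\ge\kappa^2\beta_i/\delta$, the $i$-th summand is at least $\delta\beta_i$. Thus $Q>\Lambda\delta b+E$ on $\mathring X\cap\mathcal U$.

The function $E$ does not depend on $\Lambda$ and vanishes on $\{b\le b_0/2\}$. By the choice of $K$ it tends to $+\infty$ at $\partial X$, so it is bounded below. Hence (3) holds for large $\Lambda$.
\end{proof}

\section{Non-trivial minimizer}

We prove Theorem~\ref{thm:slicing} by induction on $k$. If $k=1$, some component of $X$ is an interval on which $\Phi$ runs from $-\infty$ to $+\infty$. At a zero of $w'+\Phi$ where this function has nonnegative derivative, $Q=-2(w'+\Phi)'\le0$.

Let $k\ge2$, put $m=k-1$, and suppose that $Q>0$ everywhere. We shall construct the same situation in dimension $m$. Rescale $(\Psi,\tau)$ so that $\tau\le\frac12$. The function $\tau^2Q$ extends continuously to all frames over $X$. Over $\partial X$ it is at least $|\Psi|^2-2|\Psi||d\tau|>0$. Hence
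\begin{equation}\label{eq:margin}
\tau^2Q\ge c_0>0 .
\end{equation}
After decreasing $c_0$, all our assumptions persist when a small constant vector is added to $\Psi$. So we may assume that $0$ is a regular value of $\Psi^k|_{\partial X}$. Write $\phi=\Phi^k$ and $\Psi'=(\Psi^1,\dots,\Psi^m)$.

\subsection{Barriers}
The level sets of $\phi$ serve as barriers. On $\{|\phi|\ge L\}$ we have $\tau\le C/L$ and $d\phi=-(\phi/\tau)(d\tau-d\Psi^k/\phi)$, so $d\phi\ne0$ there when $L$ is large. For $|\lambda|\ge L$, the set $\{\phi=\lambda\}$ is the zero set of $\tau-\Psi^k/\lambda$. Along it this function has gradient bounded below and Hessian bounded above, uniformly in $\lambda$. Therefore $Y=\nabla\phi/|\nabla\phi|$ satisfies $|\dv(e^wY)|\le C_1e^w$ on $\{|\phi|\ge L\}$, with $C_1$ independent of large $L$. Fix such an $L>C_1$.

Consider the sets $\Omega$ of finite perimeter in $\mathring X$ with $\{\phi<-2L\}\subset\Omega\subset\{\phi<2L\}$. One of them is $\{\phi<L\}$. By BV compactness, this class contains a minimizer $\Omega$ of
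\[
\mathcal A(\Omega)=\int_{\partial^*\Omega\cap\mathring X}e^w+\int_{\Omega\cap\{|\phi|<2L\}}\phi e^w .
\]
Let $\lambda\in(L,2L)$ and $E=\Omega\cap\{\phi>\lambda\}$. On $E$ we have $|\Psi^k|\le2L\tau$, so $E\cap\{\tau<r\}$ has volume $O(r^2)$. Thus $\partial X$ contributes nothing to the divergence theorem on $E$, and for almost every $\lambda$,
\[
\int_E\dv(e^wY)\le\int_{\partial^*\Omega\cap\{\phi>\lambda\}}e^w-\int_{\Omega\cap\{\phi=\lambda\}}e^w .
\]
It follows that $\mathcal A(\Omega)-\mathcal A(\Omega\setminus E)\ge(L-C_1)\int_Ee^w$, so $E$ is null. The same argument applies to the complement of $\Omega$ and $-\phi$. Up to null sets, we conclude that
\begin{equation}\label{eq:barrier}
\{\phi<-L\}\subset\Omega\subset\{\phi\le L\}.
\end{equation}

Let $\Sigma$ be the closure of $\partial^*\Omega\cap\mathring X$ in $\mathring X$. Then $|\phi|\le L$ on $\Sigma$, so $\Omega$ is an unconstrained local minimizer near $\Sigma$. By interior regularity (\cite{Mor}, \cite[Theorem 2.2]{ZZ}), $\Sigma$ is a smooth embedded hypersurface $\Sigma_{\rm reg}$ outside a relatively closed set $\mathscr S$. This set has Hausdorff dimension at most $m-7$, and is empty if $m<7$.

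\subsection{The degree on the slice}
The set $\Psi'(\mathscr S)$ is null in $\R^m$. Add a small generic vector to $\Psi'$, which does not affect $\phi$ or $\Omega$. Then $0\notin\Psi'(\mathscr S)$, and $0$ is a regular value of $\Psi'$ on $X$, on $\partial X$ and on $\Sigma_{\rm reg}$.

The set $\{\Psi'=0\}$ is a compact $1$-manifold with endpoints on $\partial X$, where $\Psi^k\neq0$. By \eqref{eq:barrier}, it lies inside $\Omega$ near the endpoints with $\Psi^k<0$, and outside $\Omega$ near the others. It meets $\Sigma$ transversally in a finite set $\mathcal Z\subset\Sigma_{\rm reg}$. Up to an overall sign, the algebraic count of $\mathcal Z$ equals that of the endpoints with $\Psi^k>0$. These endpoints are the preimages of $e_k$ under $\Psi/|\Psi|$. Hence
\begin{equation}\label{eq:count}
\text{the zeros of $\Psi'|_{\Sigma_{\rm reg}}$ have algebraic count }\pm\deg\Phi\ne0 .
\end{equation}

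For a function $P$ on $\Sigma_{\rm reg}$, a number $t$ and a covector $\omega\in T^*\Sigma_{\rm reg}$, put
\[
\mathcal F_P(t,\omega)=t^2P+|\Psi'|^2-2\big\|t\,d\Psi'|_{T\Sigma}-\omega\otimes\Psi'\big\|_{\tr}.
\]
This expression is concave in $\omega$. Let $B$ be as in Lemma~\ref{lem:stable}. Applying \eqref{eq:margin} to the frames with $\nu_k=\nu$ gives $\mathcal F_B(\tau,d\tau)\ge c_0$. On $\Sigma$ we have $|\phi|\le L$, so $|d\phi|\le C/\tau$ and $|B|\le C/\tau$. Thus we can fix $\epsilon>0$ so small that $\tau_0=\tau-\epsilon$ is positive on $\mathcal Z$ and
\begin{equation}\label{eq:tau0}
\mathcal F_B(\tau_0,d\tau_0)\ge c_0/2\qquad\text{on }\Sigma_{\rm reg}\cap\{\tau_0\ge0\}.
\end{equation}

\subsection{Removing the singular set}
Embed $X$ isometrically in a Euclidean space. The set $\mathscr S_0=\mathscr S\cap\{\tau_0\ge0\}$ is compact, so $|\Psi'|\ge c_1>0$ on a neighborhood $\mathcal N$ of it. We shall choose first a large $K$ and then a small $\delta$. The constants $C$ below depend on neither.

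Since $\mathcal H^{m-6}(\mathscr S_0)=0$, we can cover $\mathscr S_0$ by finitely many open Euclidean balls $B_{r_j}(p_j)$, $j\geq1$, with $p_j\in\mathscr S_0$ and $\sum r_j^{m-6}<\delta$. If $\mathscr S_0$ is empty we take no balls. With $d_j=|x-p_j|$, define on $\Sigma_{\rm reg}$
\[
G=1+\sum_jr_j^{m-6}d_j^{3-m}.
\]
The mean curvature vector of $\Sigma_{\rm reg}$ in Euclidean space is bounded, because $|H|\le L+|\nabla w|$. So $\Delta_wd_j^2\ge2m-Cd_j$, and since $|\nabla d_j|\le1$,
\[
-\Delta_wd_j^{3-m}\ge(m-3)d_j^{1-m}-Cd_j^{2-m}\ge Kd_j^{3-m}-C_K .
\]
Lemma~\ref{lem:stable} now gives a weight $w'$ on $\Sigma_{\rm reg}$ for which $R'=R^\Sigma_{w'}$ satisfies
\begin{equation}\label{eq:hardy}
R'\ge B+K(1-G^{-1})-C_K\delta+\tfrac12|\nabla\log G|^2 .
\end{equation}
We take $\delta$ so small that $C_K\delta\le\min\{1,c_0\}$ and the closed balls miss $\mathcal Z$. Since $G\le1+\delta\operatorname{dist}(\cdot,\mathscr S_0)^{3-m}$, we may also assume that $\{G\ge4\}\subset\mathcal N$.

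Put $\theta_j=(d_j/r_j)^{(m-3)/2}$, so that $G\ge r_j^{-3}\theta_j^{-2}$. On $\Sigma_{\rm reg}$ define
\[
\tau_*=G^{-1/2},\qquad\tau_j=2r_j^{3/2}(\theta_j-1),\qquad\sigma=\min\{\tau_0,\tau_*,\tau_1,\tau_2,\dots\}.
\]
The set $X_0=\{\sigma\ge0\}$ is $\Sigma\cap\{\tau_0\ge0\}$ with the balls removed. It is a compact subset of $\Sigma_{\rm reg}$, and $\sigma>0$ on $\mathcal Z$.

\begin{lem}\label{lem:active}
For $K$ large and then $\delta$ small, $\mathcal F_{R'}(\tau_\alpha,d\tau_\alpha)>0$ at every point of $X_0$ at which $\tau_\alpha=\sigma$.
\end{lem}
\begin{proof}
Write $t=\tau_\alpha\in[0,\frac12]$ and $\omega=d\tau_\alpha$. On $X_0$ we have $|B|\le C$ and
\begin{equation}\label{eq:crude}
\mathcal F_{R'}(t,\omega)\ge t^2R'+|\Psi'|^2-2|\Psi'||\omega|-Ct .
\end{equation}

If $\tau_\alpha=\tau_0$, then \eqref{eq:tau0} and \eqref{eq:hardy} give $\mathcal F_{R'}\ge c_0/2-t^2C_K\delta>0$.

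If $\tau_\alpha=\tau_*$, then $G\ge4$, so $|\Psi'|\ge c_1$. Also $\frac12t^2|\nabla\log G|^2=2|\omega|^2$, and $2|\omega|^2-2|\Psi'||\omega|\ge-\frac12|\Psi'|^2$. By \eqref{eq:hardy} and \eqref{eq:crude},
\[
\mathcal F_{R'}\ge(K/2-C)t^2-Ct+c_1^2/2 .
\]
We fix $K$ so large that this is positive for all $t$.

If $\tau_\alpha=\tau_j$ with $j\ge1$, then $\tau_j\le\tau_*\le r_j^{3/2}\theta_j$, so $1\le\theta_j\le2$. Hence $G\ge r_j^{-3}/4\ge4$ for small $\delta$, and again $|\Psi'|\ge c_1$. Moreover $t\le2r_j^{3/2}$, $|\omega|\le2(m-3)r_j^{1/2}$ and $R'\ge-C$. So the right side of \eqref{eq:crude} is positive for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slicing}]
The smooth functions $\sigma_\ell=-\ell^{-1}\log\sum_\alpha e^{-\ell\tau_\alpha}$ satisfy $\sigma_\ell\le\sigma$ and converge uniformly to $\sigma$. The differential $d\sigma_\ell$ is a convex combination of the $d\tau_\alpha$. Along any sequence $x_\ell\to x$ in $X_0$, the coefficients of the functions with $\tau_\alpha(x)>\sigma(x)$ tend to zero. By Lemma~\ref{lem:active}, concavity and compactness, $\mathcal F_{R'}(\sigma_\ell,d\sigma_\ell)>0$ on $X_0$ for large $\ell$.

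Subtract from such a $\sigma_\ell$ a small positive regular value. We obtain a function $\tau'$, positive on $\mathcal Z$, such that $X'=\{\tau'\ge0\}\subset X_0$ is a compact manifold with smooth boundary on which $\mathcal F_{R'}(\tau',d\tau')>0$. On $\partial X'$ this inequality says that $|\Psi'|>2|d\tau'|$, so $\Phi'=\Psi'/\tau'$ is a potential. Its degree is nonzero by \eqref{eq:count}. In the interior the inequality says that $R'+|\Phi'|^2-2\|d\Phi'\|_{\tr}>0$. Hence $Q>0$ for all frames over the interior of $X'$, contrary to the induction hypothesis.
\end{proof}

\begin{cor}\label{cor:strict}
If \eqref{eq:scal}--\eqref{eq:angle} are strict everywhere, then $\deg N=0$.
\end{cor}
\begin{proof}
Apply Proposition~\ref{prop:collar} with $w_0=0$. Outside $\mathcal U$ we have $Q=R+n(n-1)\kappa^2>0$. So $Q>0$ everywhere, and Theorem~\ref{thm:slicing} applies.
\end{proof}

\section{Proof of the main theorems}

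We shall use the following fact several times. Consider a vector bundle with a connection that is smooth on $M$. A distributional section that is parallel in $\mathring M$ is smooth there. It extends smoothly to $M$ by parallel transport along segments in convex charts, and it is either identically zero or nowhere zero.

\subsection{Infinitesimal rigidity}
Assume the hypotheses of Theorem~\ref{thm:main}, and put $a=\kappa e_n$.

\begin{prop}\label{prop:static}
Equality holds in \eqref{eq:scal}--\eqref{eq:angle}. There is a positive solution $V\in C^\infty(M)$ of \eqref{eq:static} such that
\begin{equation}\label{eq:V}
\Delta V=n\kappa^2V,\quad\hat A_i=S_i,\quad\partial_{\eta_i}V=-\kappa N_i^nV,\quad\sum_i\int_{F_i}VN_i=-na\int_MV .
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: multipliers.} For a metric $g'$ and a vector $a'\in\R^n$, let $\mathcal C(g',a')$ be the collection of continuous functions
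\begin{gather*}
R(g')+n(n-1)|a'|^2,\qquad H_i(g')+(n-1)\langle a',N_i\rangle-\tfrac12(\tr_gS_i+\tr_{g'}S_i),\\
\alpha_{ij}(g')-\arccos\langle N_i,N_j\rangle
\end{gather*}
on $M$, $F_i$ and $F_{ij}$ ($i<j$). These are never all positive. This follows from \eqref{eq:trace} and Corollary~\ref{cor:strict}, after rotating $a'$ to $|a'|e_n$. On the other hand, $\mathcal C_0=\mathcal C(g,a)\ge0$.

Let $\dot{\mathcal C}$ be the derivative at $(g,a)$ in a direction $(h,\dot a)$. If $\mathcal C_0+\dot{\mathcal C}>0$, then
\[
\mathcal C(g+th,a+t\dot a)=(1-t)\mathcal C_0+t(\mathcal C_0+\dot{\mathcal C})+O(t^2)>0
\]
for small $t>0$, which is impossible. So the affine space of all $\mathcal C_0+\dot{\mathcal C}$ misses the open cone of positive functions. By the Hahn--Banach and Riesz theorems, there are nonnegative measures $(\mathfrak m,2\mathfrak m_i,2\mathfrak m_{ij})$, not all zero, that together annihilate $\mathcal C_0$ and every $\dot{\mathcal C}$.

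Variations $h$ supported in $\mathring M$ show that $\mathfrak m$ solves \eqref{eq:static} there. This equation is equivalent to $\nabla^2V=V(\Ric-\frac R{n-1}g)$, which says that $(V,dV)$ is parallel for a smooth connection. Hence in $\mathring M$ the measure $\mathfrak m$ has a density $V\ge0$ that extends smoothly to $M$.

\emph{Step 2: the boundary measures.} Subtract $V$ times the respective Riemannian measure from $\mathfrak m$, $\mathfrak m_i$ and $\mathfrak m_{ij}$. Call the differences $\mathfrak m'$, $\mathfrak m_i'$ and $\mathfrak m_{ij}'$. Then $\mathfrak m'\ge0$ is supported on $\partial M$. By \eqref{eq:green}, for every $h$,
\begin{multline}\label{eq:measures}
\int\dot R\,d\mathfrak m'+2\sum\int\dot H_i\,d\mathfrak m_i'+2\sum\int\dot\alpha_{ij}\,d\mathfrak m_{ij}'\\
=\sum\int_{F_i}\big\langle VA_i-(\partial_{\eta_i}V)g|_{F_i},h\big\rangle-\sum\int\langle S_i,h\rangle\,d\mathfrak m_i .
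\end{multline}
For $h=\psi g$ we have $\dot R=-(n-1)\Delta\psi-R\psi$ and $2\dot H_j=(n-1)\partial_{\eta_j}\psi-H_j\psi$. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$.

First take $\psi=s_i^2\chi(s_i/r)$ and let $r\to0$. Then $\psi\to0$ in $C^1$, while $\Delta\psi$ is bounded and tends pointwise to $2\cdot\mathbf 1_{F_i}$. So $\mathfrak m'(F_i)=0$ for all $i$, and $\mathfrak m'=0$.

Next take $\psi=\psi_0s_i\chi(s_i/r)$ with $\psi_0$ an arbitrary smooth function. In the limit we get $\sum_j\langle\eta_i,\eta_j\rangle\mathfrak m_j'=0$ on $F_i$. On the set of points that lie in exactly the faces indexed by $I$, the matrix $(\langle\eta_i,\eta_j\rangle)_{i,j\in I}$ is invertible. So all $\mathfrak m_j'$ vanish.

Now \eqref{eq:measures} involves no derivatives of $h$, so it holds for bounded Borel $h$. Taking $h=0$ on the edges gives
\begin{equation}\label{eq:bdry}
VA_i-(\partial_{\eta_i}V)g|_{F_i}=VS_i .
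\end{equation}
Since the normals at a point are independent, the values $\dot\alpha_{ij}$ can be prescribed independently. So $\mathfrak m_{ij}'=0$. Thus all the measures have density $V$, and $V\not\equiv0$.

\emph{Step 3: positivity.} Suppose that $V(x)=0$. Then $x$ is a minimum of $V$, so $dV$ vanishes on the vectors tangent to all faces through $x$. By \eqref{eq:bdry}, it also vanishes on their normals. Then $(V,dV)=0$ at $x$, and $V\equiv0$, a contradiction. So $V>0$.

As the measures annihilate $\mathcal C_0\ge0$, we get $\mathcal C_0=0$. The traces of \eqref{eq:static} and \eqref{eq:bdry} now give the first and third identities in \eqref{eq:V}. The second is \eqref{eq:bdry}, and the fourth comes from the variation $\dot a$.
\end{proof}

\subsection{Global rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\kappa=0$, then $V$ is constant by \eqref{eq:V}, and we normalize $V=1$.

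\emph{Step 1: coordinates.} For each index $c$ with $a^c=0$, let $u^c\in H^1(M)$ be a weak solution of
\[
\dv(V^2\nabla u^c)=0\ \text{ in }M,\qquad V\partial_{\eta_i}u^c=N_i^c\ \text{ on }F_i .
\]
The last identity in \eqref{eq:V} is the solvability condition. If $\kappa>0$, put $u^n=1/(\kappa V)$. It satisfies the same boundary condition, by \eqref{eq:V}. Let $\xi^c=V\nabla u^c$, and regard $\xi=V\,du$ as a map $TM\to\R^n$. Then $\xi(\eta_i)=N_i$.

Choose a smooth vector field $\xi_0^c$ with $\langle\xi_0^c,\eta_i\rangle=N_i^c$ on each $F_i$. On a domain with corners, an $L^2$ one-form lies in $H^1$ if its differential and codifferential are in $L^2$ and its normal trace vanishes \cite[Theorem 4.1]{MTV}. Applying this to $\xi^c-\xi_0^c$ gives $\xi^c\in H^1$.

Moreover, $\xi^c-\xi^c_0$ is an $H^1$-limit of smooth fields tangent to all faces. Indeed, in a chart having the $\rho_i$ among its coordinates, tangency means that the $i$-th component vanishes on $\{\rho_i=0\}$, and each component can be approximated separately. Hence Lemma~\ref{lem:reilly} applies to $\xi^c$, with $p_i=N_i^c$.

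\emph{Step 2: the Reilly formula.} Each $D\xi^c=V\nabla^2u^c+dV\otimes du^c+du^c\otimes dV$ is symmetric. It is trace-free if $a^c=0$. If $\kappa>0$, then $D\xi^n=-\nabla^2V/(\kappa V)$ has trace $-n\kappa$. Summed over $c$, the left side of Lemma~\ref{lem:reilly} is therefore
\[
\sum_c\int_MV|D\xi^c+a^c\,\mathrm{id}|^2-n(n-1)\kappa^2\int_MV .
\]
On the right, the edge terms vanish, since $\sin\alpha_{ij}\langle N_i,\xi(\eta_{ij})\rangle=\langle N_i,N_j\rangle-\cos\alpha_{ij}=0$. On $F_i$, let $v_l$ be the frame dual to $\theta^l$, so that $dN_i(v_l)=\lambda_lE_l$. Since $\hat A_i=S_i$, we have $H_i=\sum\lambda_l+(n-1)\partial_{\eta_i}\log V$. The summed integrand on $F_i$ is thus
\[
-V\sum_l\lambda_l|\xi(v_l)-E_l|^2-(n-1)\partial_{\eta_i}V .
\]
Because $\Delta V=n\kappa^2V$, the last term integrates to $-n(n-1)\kappa^2\int_MV$. We conclude that
\begin{equation}\label{eq:parallel}
D\xi^c=-a^c\,\mathrm{id}\qquad\text{for all }c .
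\end{equation}
In particular, $u=(u^1,\dots,u^n)$ is smooth on $M$.

\emph{Step 3: $\xi$ is an isometry at each point.} Since equality holds in \eqref{eq:angle}, $\xi$ is isometric on the span of the normals at any boundary point. Lemma~\ref{lem:onto} then shows that
\begin{equation}\label{eq:onto}
\text{each $y\in S^{n-1}$ equals $\xi(v)$ for some unit vector $v\in TM$.}
\end{equation}
We claim that the Gram matrix $\mathcal G=\xi\xi^*=(\langle\xi^c,\xi^d\rangle)$ is constant. For $\kappa=0$ this is immediate from \eqref{eq:parallel}.

For $\kappa>0$ we have $\nabla V=-\kappa V\xi^n$ and $\nabla^2V=\kappa^2Vg$. So $|\nabla V|^2-\kappa^2V^2=\kappa^2V^2(|\xi^n|^2-1)$ is constant. It is nonnegative by \eqref{eq:onto} with $y=e_n$. At a maximum point $x_0$ of $V$, the vector $\xi^n$ lies in the span of the normals. There $|\xi^n|^2=\langle\xi(\xi^n),e_n\rangle\le|\xi^n|$. Thus $|\xi^n|\equiv1$, and $\xi(\xi^n)=e_n$ at $x_0$. For $c<n$, \eqref{eq:parallel} reads $\nabla_v\xi^c=-\langle v,\xi^c\rangle\nabla\log V$, so
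\[
v\langle\xi^c,\nabla V\rangle=\langle v,\xi^c\rangle\big(\kappa^2V-|\nabla V|^2/V\big)=0 .
\]
Evaluating at $x_0$ gives $\xi^c\perp\nabla V$ everywhere. It follows that $\langle\xi^c,\xi^d\rangle$ is constant for $c,d<n$, which proves the claim.

At every point, $\xi$ has the same image as $\mathcal G$. By \eqref{eq:onto}, $\mathcal G$ is therefore invertible, and $\langle\mathcal G^{-1}y,y\rangle=|v|^2=1$ for all unit $y$. So $\mathcal G$ is the identity and $g=V^2u^*g_E$. This says that $u:M\to\mathbb M_\kappa$ is a local isometry. The outward Euclidean normal of $F_i$ is $du(V\eta_i)=N_i$, and its Euclidean second fundamental form is $V^{-1}\hat A_i=V^{-1}S_i\ge0$.

\emph{Step 4: convexity.} The image of a small neighborhood of a boundary point is, in suitable affine coordinates, a piece of the epigraph of $\max_i\psi_i$. Here each $\psi_i$ is smooth and has nonnegative Hessian wherever it attains the maximum. Such a function is convex: after adding $\epsilon|x|^2$ and any affine function, it has no interior maximum on a segment. So $u$ maps a neighborhood of each point of $(M,u^*g_E)$ isometrically onto a convex set. A shortest path between two points of $M$ is then mapped to a straight segment of the same length. Hence $u$ is injective and $u(M)$ is convex.
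\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KY}]
For $N=\bar N\circ f$ we have $\|dN\|_{\tr}\le\|df\|\,\bar H\circ f\le\hat H$. Theorem~\ref{thm:main} applies, and both inequalities are equalities. Identify $M$ with its image and use Euclidean norms. The tangent spaces at $x$ and $f(x)$ coincide, and
\[
\tr(d\bar N\circ df)=\tr dN=\|dN\|_{\tr}=\|df\|\tr d\bar N .
\]
If $d\bar N>0$, evaluation in an eigenbasis gives $df=\lambda\,\mathrm{id}$ with $\lambda=\|df\|$. Then $d\lambda\wedge dx=0$, so $\lambda$ is constant when $n\ge3$. It is positive since $\deg f\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Gromov}]
Put $N_i=\bar N_i\circ f$, where $\bar N_i$ is the Euclidean normal of $\bar F_i$. The model satisfies \eqref{eq:mean} and \eqref{eq:angle} with equality, and $\|dN_i\|_{\tr}\le\|d\bar N_i\|_{\tr}\circ f$. So $M$ satisfies \eqref{eq:mean} and \eqref{eq:angle}. For an interior point $o$ of $\bar M$ we have $\langle N_i,f-o\rangle>0$ near $F_i$. The map defining $\deg N$ is thus homotopic to $(f-o)/|f-o|$, and $\deg N=\deg f$. Theorem~\ref{thm:main} now gives everything except the last assertion.

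In the last case, equality forces $\|df\|=1$. As in the previous proof, $f(x)=\lambda x+b$. Then $\lambda=1$ if $\kappa=0$, and $b^n=0$ if $\kappa>0$. In both cases $f$ is the restriction of an isometry of $\mathbb M_\kappa$.
\end{proof}

\subsection{Rigidity of initial data sets}
From now on $\partial M$ is smooth, with outward normal $\eta$ and distance function $s$. For a vector field $U$ and a $2$-tensor $q$, not necessarily symmetric, put
\begin{gather*}
2\mu=R+(\tr q)^2-|q|^2-2\dv U-|U|^2,\\
J=\dv q-d\tr q+q(U,\cdot),\qquad H_U=H+\langle U,\eta\rangle,\qquad P=\tr_{\partial M}q .
\end{gather*}
The divergence of $q$ is taken in the first slot.

\begin{prop}\label{prop:ids}
If $\mu>|J|$ and $H_U>\sqrt{P^2+\|dN\|_{\tr}^2}$, then $\deg N=0$.
\end{prop}
\begin{proof}
Let $c=\min(\mu-|J|)$. Fix a smooth function $\gamma_0$ on $[0,1)$ that vanishes on $[0,\frac12]$ and equals $3/(1-r)$ near $r=1$. Then $\gamma_0^2-2|\gamma_0'|\ge-C_0$ for some $C_0>0$. Choose $T_0$ with $C_0<cT_0^2$, and then $t>0$ with $4tT_0\max|\tr q|\le c$. Let $u$ be the solution given by Lemma~\ref{lem:exist}, and let $\bar g=g+du^2$ and $Z$ be as in Lemma~\ref{lem:jang}. In the rest of this proof we use the metric $\bar g$.

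Let $\psi>0$ be the first eigenfunction of the form $\int_M|2\nabla\psi-\psi Z|^2$ on $H^1(M)$. Then
\[
-4\Delta\psi+(2\dv Z+|Z|^2)\psi\ge0,\qquad2\partial_{\bar\eta}\psi=\langle Z,\bar\eta\rangle\psi .
\]
By Lemma~\ref{lem:jang}, the weight $w_0=2\log\psi$ satisfies $\bar R_{w_0}\ge c$ on $\{|u|\le2T_0\}$, and $\bar H+\partial_{\bar\eta}w_0>\|dN\|_{\tr}$ on $\partial M$. Apply Proposition~\ref{prop:collar} with $\kappa=0$ and $\mathcal U\subset\{|u|<T_0/2\}$.

Choose $T\in[T_0,2T_0]$ such that $\pm T$ are regular values of $u$. Replace $X$ by $X\cap\{|u|\le T\}$, and add $T^{-1}\gamma_0(|u|/T)e_1$ to $\Phi$. Near the new boundary, $\Phi=3e_1/(T-|u|)$. As $|\nabla u|\le1$, this is again a potential, and it has the same degree. Nothing changes on $\mathcal U$. Outside $\mathcal U$ we have $Q\ge c-C_0T^{-2}>0$. Theorem~\ref{thm:slicing} gives $\deg N=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ids}]
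Keep $g$ fixed, and consider the quadratic map $\mathcal C(q,U)=(\mu,J,H_U,P)$ into a space of continuous sections. The inequalities of Proposition~\ref{prop:ids} define an open convex subset $\mathcal O$ of this space, which $\mathcal C$ misses. For the given $q$, the point $\mathcal C_0=\mathcal C(q,0)$ lies in $\overline{\mathcal O}$. The derivative $\dot{\mathcal C}$ at $(q,0)$ has components
\[
\tr q\tr\dot q-\langle q,\dot q\rangle-\dv\dot U,\quad\dv\dot q-d\tr\dot q+q(\dot U,\cdot),\quad\langle\dot U,\eta\rangle,\quad\tr_{\partial M}\dot q .
\]
Suppose that $\mathcal O$ contains a ball of radius $r$ about $\mathcal C_0+\dot{\mathcal C}$. By convexity it contains a ball of radius $tr$ about $\mathcal C_0+t\dot{\mathcal C}$, and hence contains $\mathcal C(q+t\dot q,t\dot U)$ for small $t>0$. This is impossible.

By the Hahn--Banach theorem there is a functional $\ell\ne0$ that annihilates every $\dot{\mathcal C}$ and satisfies $\ell\ge\ell(\mathcal C_0)$ on $\overline{\mathcal O}$. Represent it by measures $(V,-Y,\mathfrak a,\mathfrak b)$, where $Y$ is vector-valued. The set $\overline{\mathcal O}$ is preserved by adding $(\mu',J',0,0)$ with $\mu'\ge|J'|$, so $|Y|\le V$. Testing with $\dot U=s\chi(s/r)\nabla s$ and letting $r\to0$ shows that $V$, and hence $Y$, gives no mass to $\partial M$.

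Interior variations $\dot U$ give $dV=q(\cdot,Y)$. Interior variations $\dot q$ show that $L=\nabla Y-Vq$ satisfies $L=(\tr L)g$, so $L=0$. Thus
\begin{equation}\label{eq:VY}
dV=q(\cdot,Y),\qquad\nabla Y=Vq ,
\end{equation}
and $(V,Y)$ is smooth on $M$. For general variations, integration by parts leaves
\[
\int\langle\dot U,\eta\rangle\,d\mathfrak a+\int\tr_{\partial M}\dot q\,d\mathfrak b=\int_{\partial M}\big(V\langle\dot U,\eta\rangle+\dot q(\eta,Y^T)-\langle Y,\eta\rangle\tr_{\partial M}\dot q\big).
\]
Hence $Y$ is normal to $\partial M$, and $\mathfrak a$ and $\mathfrak b$ have densities $V$ and $-\langle Y,\eta\rangle$. Since $\ell\ne0$, the parallel section $(V,Y)$ is nowhere zero. So $V>0$.

By \eqref{eq:VY}, $V^2-|Y|^2$ is a nonnegative constant. Suppose that it is zero. Then $Y=\varsigma V\eta$ on $\partial M$, with $\varsigma=\pm1$ locally constant. Replace the entries $(H,P)$ of $\mathcal C_0$ by $(\sqrt{K^2+\|dN\|_{\tr}^2},\varsigma K)$. The new point lies in $\overline{\mathcal O}$, so
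\[
\int_{\partial M}V\Big(\sqrt{K^2+\|dN\|_{\tr}^2}-K\Big)\ge\int_{\partial M}V(H-|P|).
\]
The right side is positive because $dN\not\equiv0$, while the left side tends to zero as $K\to\infty$. This is a contradiction, and we may normalize $V^2-|Y|^2=1$.

The form $Y^\flat$ is closed, since $q$ is symmetric. Locally $Y=\nabla u$, where $u$ is constant along $\partial M$ and $\nabla^2u=\sqrt{1+|\nabla u|^2}\,q$. In the notation of the appendix with $U=0$, this gives $\Theta=0$. It also gives $Z=0$, because $\varphi=1/V$ and $d\log V=q(\cdot,Y)/V$. By Lemma~\ref{lem:jang} with $t=0$, the metric $\bar g=g+Y^\flat\otimes Y^\flat$ has $\bar R\ge0$ and $\bar H\ge\|dN\|_{\tr}$. Theorem~\ref{thm:main} shows that $(M,\bar g)$ is a convex Euclidean domain with Gauss map $N$. Thus $M$ is simply connected with connected boundary, and $u$ can be chosen globally with $u|_{\partial M}=0$.
\end{proof}

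\appendix
\section{The Jang equation with a drift}

We adapt the computations of \cite{SY,Yau} to a general pair $(q,U)$. Pull $q$ and $U$ back to the product $M\times\R$, with vertical coordinate $z$. Let $\Gamma$ be the graph of $u$, with metric $\bar g=g+du^2$. Let $\nu$ be its upward unit normal, $A$ its second fundamental form and $H_\Gamma$ its mean curvature. Put
\[
\varphi=\langle\nu,\partial_z\rangle,\qquad\Theta=H_\Gamma+\tr_\Gamma q+\langle U,\nu\rangle .
\]
On $\Gamma$, identify vectors with covectors and put
\[
\zeta=d\log\varphi,\qquad\omega=q(\cdot,\nu),\qquad\omega'=q(\nu,\cdot),\qquad Z=\zeta-\omega+U^T .
\]

\begin{lem}\label{lem:jang}
Suppose that $\Theta=-tu$ on an open subset of $M$, with $t\ge0$. Then on this set
\[
\bar R-2\dv_\Gamma Z-|Z|^2\ge2(\mu-|J|)-2t|u||\tr q| .
\]
If also $u=0$ and $H_U\ge|P|$ along $\partial M$, then $\bar H+\langle Z,\bar\eta\rangle\ge\sqrt{H_U^2-P^2}$. Here $\bar H$ and $\bar\eta$ are the mean curvature and outward normal of $\partial M$ for $\bar g$.
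\end{lem}
\begin{proof}
Vertical translation preserves $\Theta$, and $\partial_z=\varphi\nu+\nabla^\Gamma z$. So the variation of $\Theta$ along $\varphi\nu$ is $t|\nabla^\Gamma z|^2$. That is,
\begin{multline}\label{eq:jacobi}
t(1-\varphi^2)=-\Delta_\Gamma\varphi+\langle\omega+\omega'-U^T,\nabla\varphi\rangle\\
+\big(\tr_\Gamma\nabla_\nu q+\langle\nabla_\nu U,\nu\rangle-\Ric(\nu,\nu)-|A|^2\big)\varphi .
\end{multline}
Multiply by $2/\varphi$ and substitute
\begin{align*}
2\Ric(\nu,\nu)&=R-\bar R+H_\Gamma^2-|A|^2,\\
\tr_\Gamma\nabla_\nu q&=\dv_\Gamma\omega+H_\Gamma q(\nu,\nu)-\langle q,A\rangle-(\dv q-d\tr q)(\nu),\\
\langle\nabla_\nu U,\nu\rangle&=\dv U-\dv_\Gamma U^T-H_\Gamma\langle U,\nu\rangle .
\end{align*}
We have $|q|^2=|q|_{T\Gamma}|^2+|\omega|^2+|\omega'|^2+q(\nu,\nu)^2$, and $H_\Gamma+\langle U,\nu\rangle-q(\nu,\nu)=\Theta-\tr q$. Completing squares gives
\begin{multline*}
\bar R-2\dv_\Gamma Z-|Z|^2=2\mu+2J(\nu)+\Theta^2-2\Theta\tr q\\
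+\big|A+q|_{T\Gamma}\big|^2+|\zeta-\omega'|^2+2t(1-\varphi^2)/\varphi .
\end{multline*}
This proves the first assertion.

Along $\partial M$, write $\nu=\cos\theta\,\eta+\sin\theta\,\partial_z$ with $0<\theta<\pi$. Then $\bar\eta=\sin\theta\,\eta-\cos\theta\,\partial_z$, and
\[
\bar H+\langle U,\bar\eta\rangle=H_U\sin\theta,\quad\zeta(\bar\eta)=-\cot\theta\,A(\bar\eta,\bar\eta),\quad\omega(\bar\eta)=\sin\theta\cos\theta\,q(\eta,\eta).
\]
The equation $\Theta=0$ reads $A(\bar\eta,\bar\eta)+H_U\cos\theta+P+\sin^2\theta\,q(\eta,\eta)=0$. Therefore
\[
\bar H+\langle Z,\bar\eta\rangle=\frac{H_U+P\cos\theta}{\sin\theta}\ge\sqrt{H_U^2-P^2},
\]
by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{lem:exist}
If $H_U>|P|$ and $t>0$, then $\Theta=-tu$ has a solution $u\in C^\infty(M)$ with $u|_{\partial M}=0$.
\end{lem}
\begin{proof}
Replace $q$ by $\lambda q$ and use the continuity method in $\lambda\in[0,1]$. For $\lambda=0$, the function $u=0$ is a solution. The linearization of $\Theta+tu$ is elliptic with zeroth-order coefficient $t>0$, so the set of solvable $\lambda$ is open.

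For closedness, the maximum principle gives $t|u|\le\max|\tr q|$. As $K\to\infty$, the value of $\Theta$ for the graph of $\pm Ks$ converges uniformly on a collar, with limit $\pm H_U+\lambda P$ on $\partial M$. So on a fixed thin collar, $Ks$ and $-Ks$ are upper and lower barriers for large $K$. This bounds $|\nabla u|$ on $\partial M$. At an interior minimum of $\varphi$, \eqref{eq:jacobi} gives $t(1-\varphi^2)\le C\varphi$. This bounds $|\nabla u|$ on $M$. The H\"older gradient estimates and Schauder estimates \cite[Chapters 13 and 6]{GT} now bound all derivatives, uniformly in $\lambda$.
\end{proof}

\end{document}
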